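\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\CE}{\mathcal{CE}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[On the no-slip paradox for the thin-film equation]{On the no-slip paradox for weak solutions of the thin-film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin-film equation; No-slip paradox; Nonlinear mobility; Gradient flow; Contact line.}
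\subjclass[2020]{35K65; 35K25; 35R35; 76A20}

\begin{document}

\begin{abstract}
We prove that every weak solution with finite dissipation of the one-dimensional thin-film equation with mobility $h^n$, $n\ge 3$, has constant support. This was known for $n\ge4$, is false for $n<3$, and was conjectured in the remaining range, which contains the no-slip case $n=3$. The result also holds for radial solutions in every dimension. The proof follows the contact line by means of a deterministic particle, whose displacement is controlled by the Energy-Dissipation functional alone.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the support of non-negative solutions to the thin-film equation
\begin{equation}\label{eq:main}
    \partial_t h+\partial_x\bigl(\vartheta(h)\,\partial_x^3h\bigr)=0\qquad\text{in $(0,T)\times\Omega$}\,,
\end{equation}
where $\Omega\subset\R$ is an open interval and the {\em mobility} is $\vartheta(h)=h^n$, unless stated otherwise. The unknown $h$ is the height of a viscous film driven by surface tension, and the boundary of its support is the {\em contact line}. The no-slip condition at the substrate leads to $n=3$, while smaller exponents model slippage. Huh and Scriven \cite{HS} observed that a wedge of liquid cannot move without slip unless it dissipates energy at an infinite rate (see also \cite{DD}). This is known as the {\em no-slip paradox}.

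When $0<n<3$, contact lines do move. There are spreading source-type solutions \cite{BPW}, and suitably constructed weak solutions eventually wet the whole of a bounded domain \cite{BBD,BP}. They propagate with finite speed \cite{Be1,Be2}, and their waiting times are understood in detail \cite{DF,Fi}.

When $n\ge3$, weak solutions still exist for all non-negative data in $H^1$ of a bounded interval \cite{BF,BBD}, but there are no source-type solutions \cite{BPW}. Beretta, Bertsch and Dal Passo \cite{BBD} proved in 1995 that the support of the solutions they construct does not shrink if $n\ge 3/2$, and is constant if $n\ge4$. The mathematical form of the no-slip paradox is the conjecture that
\begin{center}
    {\em the support is constant in time for every $n\ge3$}
\end{center}
(see the discussions in \cite{BBD,Ber,DF,Fi}). It is supported by the analysis of small slip lengths $\lambda$, for which spreading is slowed down by a factor $\log(1/\lambda)$ \cite{DM,GGO,GO}. However, we know of no earlier proof for any exponent $3\le n<4$. The argument of Huh and Scriven does not provide one, because a weak solution need not look like a wedge.

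We prove the conjecture in one dimension, and for radial solutions in every dimension. No assumption is made on contact angles, on entropy estimates, or on the way the solution was constructed. Our starting point is the approach of Fagioli and Tse \cite{FT} to first-order equations with nonlinear mobility. They follow the mass by deterministic particles, and replace the equation by an Energy-Dissipation functional that is evaluated on the cells between the particles. This requires neither a concave mobility nor a geodesically convex energy, which makes it suitable for \eqref{eq:main}. Here we use the idea to analyse a given solution, with a single particle and a single cell.

\subsection{Background and methodology}\label{sec:method}
The discussion in this subsection is informal. Equation \eqref{eq:main} is the gradient flow of $\calF(h)=\frac12\int|\partial_xh|^2dx$. Along a solution of the continuity equation $\partial_th+\partial_xj=0$, the two terms of its Energy-Dissipation functional are
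\[
    \calR=\frac12\int_{\{h>0\}}\frac{j^2}{h^n}\,dx\,,\qquad \calR^*=\frac12\int_{\{h>0\}}h^n|\partial_x^3h|^2\,dx\,.
\]
For solutions of \eqref{eq:main} the two coincide. We keep them apart, since the first controls motion and the second controls shape, and we only use that the {\em action} $\int_0^T(\calR+\calR^*)\,dt$ is finite.

Let $Z(t,x)$ be the mass to the left of $x$, and let $X(t,z)$ be its pseudo-inverse, i.e.\ the position of the particle with label $z$. Then
\[
    \calR=\frac12\int|\partial_tX|^2\,h^{1-n}\,dz\,.
\]
Suppose that the contact line has label $z_0$, and that all particles with nearby labels move. If $h\lesssim|z-z_0|^{q}$, this has infinite action as soon as $q(n-1)\ge1$. The bound on $\calF$ gives $q=1/3$, which explains the known threshold $n\ge4$. A wedge has $q=1/2$, which would give $n\ge3$. But no bound with $q=1/2$ follows from $\calF$ and $\calR^*$. Indeed, $\calR^*$ vanishes on every parabolic cap, so the film may end in a cascade of ever smaller and steeper droplets that merge and split in the course of time.

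To deal with such configurations we let the particle change its label. We first measure the position of the contact line by a Legendre transform of the pseudo-inverse,
\[
    Y_\eps(t)=\min_z\Bigl\{X(t,z)-\frac z\eps\Bigr\}=\min_x\Bigl\{x-\frac{Z(t,x)}\eps\Bigr\}\,,
\]
normalised by $z_0=0$. The minimum is attained at height $\eps$, where the film may be very steep. We therefore make the particle slide downhill, to a height no lower than $\eta\ll\eps$, by placing it at a minimiser of
\[
    x\mapsto x-\frac{Z(t,x)}\eps+\max\{h(t,x),\eta\}\,.
\]
We attach a small cell to the particle, wait until the film in the cell has changed by a fixed fraction, and then minimise again. Minimality leaves only three shapes for the cell.
\begin{itemize}
    \item In a {\em flat cell} the height varies on a length comparable to the height itself. Moving such a cell costs action, as in \cite{HS}.
    \item A {\em neck} is strongly convex, which forces $\calR^*$ to be large for as long as it exists.
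    \item An {\em edge} is steep, lies at height about $\eta$, and is connected to a point of height about $\eps$. This connection bounds its slope: for $n=3$, by a multiple of $\log(1/\eta)^{1/5}$.
\end{itemize}
Flat cells and necks are paid for by the action at small heights, which is small. For edges, we choose $\eta$ so that the action at heights comparable to $\eta$ is less than $1/\log(1/\eta)$. This outweighs the slope, and it follows that $Y_\eps$ is almost constant.

\subsection{Notation, assumptions and definitions}

\subsubsection*{Notation}
Subscripts $x$ denote spatial derivatives. We write $\supp h(t)$ for the closure in $\Omega$ of $\{h(t,\cdot)>0\}$, and $\{h>0\}$ for the positivity set in $(0,T)\times\Omega$.

\subsubsection*{Assumptions}
The time $T$ is finite, and the interval $\Omega$ may be unbounded. In order to include radial solutions, we allow a weight $\omega\in C^1(\Omega)$, $\omega>0$, in the continuity equation. For \eqref{eq:main} itself, $\omega\equiv1$.

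\subsubsection*{Definitions}

\begin{defi}\label{def:CE}
A pair $(h,j)$ belongs to $\CE_\omega(0,T)$ if
\begin{enumerate}[label=(\roman*)]
    \item $h\in C([0,T]\times\Omega)$ is non-negative, and $\omega h(t)\in L^1(\Omega)$ for every $t$;
    \item $j\in L^1((0,T)\times K)$ for every compact $K\subset\Omega$;
    \item for $0\le s<t\le T$ and every Lipschitz function $\varphi$ whose derivative has compact support in $\Omega$,
    \begin{equation}\label{eq:CE}\tag{CE}
        \int_\Omega\varphi\,\omega\,h(t)\,dx-\int_\Omega\varphi\,\omega\,h(s)\,dx=\int_s^t\!\!\int_\Omega\varphi'\,j\,dx\,dr\,.
    \end{equation}
\end{enumerate}
\end{defi}

Since $\varphi$ need not vanish at the ends of $\Omega$, no mass enters or leaves there. The total mass is constant, and the cumulative distribution function satisfies
\[
    Z(t,x):=\int_{\inf\Omega}^x\omega\,h(t)\,dx'\,,\qquad Z_x=\omega h\,,\qquad\partial_tZ=-j\,.
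\]
The function $Z$ is continuous. Indeed, it is locally Lipschitz in $x$, uniformly in $t$, and its local averages in $x$ are continuous in $t$ by \eqref{eq:CE}.

\begin{defi}[Curves of finite action]\label{def:action}
A pair $(h,j)\in\CE_\omega(0,T)$ has {\em finite action} if $j=0$ almost everywhere on $\{h=0\}$, if $h_{xxx}\in L^2_{loc}(\{h>0\})$, and if the function
\[
    e:=\frac{j^2}{h^n}+h^nh_{xxx}^2\quad\text{on $\{h>0\}$}\,,\qquad e:=0\quad\text{elsewhere}\,,
\]
belongs to $L^1((0,T)\times K)$ for every compact $K\subset\Omega$.
\end{defi}

By Fubini's theorem, for almost every $t$ the function $h(t)$ is then of class $H^3_{loc}\subset C^2$ on its positivity set.

Radial solutions of $\partial_th+\operatorname{div}(\vartheta(h)\nabla\Delta h)=0$ in dimension $d\ge2$ are regarded as functions of the radius $x\in\Omega\subset(0,\infty)$, so that $\Delta h=h_{xx}+(d-1)h_x/x$. For $d=1$ the interval $\Omega$ is arbitrary, $x^{d-1}\equiv1$ and $\Delta h=h_{xx}$.

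\begin{defi}[Weak solutions]\label{def:weak}
A non-negative function $h\in C([0,T]\times\Omega)$ with $h_{xxx}\in L^2_{loc}(\{h>0\})$ is a {\em weak solution} in dimension $d$ (radial if $d\ge2$) if
\begin{equation}\label{eq:finite-dissipation}
    \sup_{t\in[0,T]}\int_\Omega h_x^2\,x^{d-1}dx+\iint_{\{h>0\}}\vartheta(h)\,|(\Delta h)_x|^2\,x^{d-1}dx\,dt<\infty\,,
\end{equation}
and if $(h,j)\in\CE_\omega(0,T)$ for $\omega=x^{d-1}$, where $j=\omega\,\vartheta(h)(\Delta h)_x$ on $\{h>0\}$ and $j=0$ elsewhere.
\end{defi}

\begin{remark}
For $d=1$ this class contains the non-negative weak solutions in the sense of Bernis and Friedman \cite{BF} and of \cite{BBD}. No condition is imposed at the contact line, and solutions in this class are in general not unique \cite{BBD}.
\end{remark}

\subsection{Origins of the method and connections to related estimates}
The splitting of the dissipation into $\calR+\calR^*$ goes back to De Giorgi (see \cite{AGS}), and the functional $\calR$ with nonlinear mobility was studied in \cite{DNS}. Its use along deterministic particles comes from \cite{FT}; see also \cite{DPR}.

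Two of our estimates have close relatives in the thin-film literature. Lemma~\ref{lem:cell} is a local variant of the argument by which Bernis and Friedman \cite{BF} obtain H\"older continuity in time, with the dissipation in place of the energy. The principle that the dissipation controls slopes up to a logarithm, which lies behind Lemma~\ref{lem:edge} and \eqref{eq:slope-slip}, is central to the work of Giacomelli and Otto \cite{GO} and of Delgadino and Mellet \cite{DM} on Tanner's law. The identity $(hh_{xx}-h_x^2/2)_x=hh_{xxx}$ used to prove it is classical. The new ingredient is the particle of Section~\ref{sec:particle}, which makes these estimates applicable without a slip length and without information on the zero set.

\subsection{Main results}

\begin{mainthm}\label{thm:A}
Let $n\ge3$, and let $h$ be a weak solution in dimension one, or a radial weak solution in dimension $d\ge2$, in the sense of Definition~\ref{def:weak}. Then
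\[
    \supp h(t)=\supp h(0)\qquad\text{for every $t\in[0,T]$}\,.
\]
\end{mainthm}

The source-type solutions of \cite{BPW}, started at a positive time, show that the range of $n$ is optimal. The role of \eqref{eq:finite-dissipation} is illustrated, for $n>3$, by the receding wave
\[
    h(t,x)=(x-ct)_+^{3/n}\,,\qquad c=\tfrac3n\bigl(\tfrac3n-1\bigr)\bigl(\tfrac3n-2\bigr)>0\,,
\]
which solves \eqref{eq:main} with flux $j=ch$ and has infinite dissipation near its contact line.

Theorem~\ref{thm:A} is a consequence of a statement in which the equation no longer appears.

\begin{mainthm}\label{thm:B}
Let $n\ge3$, and let $(h,j)\in\CE_\omega(0,T)$ have finite action. Then $\supp h(t)$ does not depend on $t\in[0,T]$.
\end{mainthm}

Theorem~\ref{thm:B} applies, for instance, to fluxes $j=\vartheta(h)(h_{xxx}+f)$ in which $\vartheta(s)$ is comparable to $s^n$ on bounded sets, provided that $j^2/\vartheta(h)$ and $\vartheta(h)f^2$ are integrable. Thus gravity cannot move the contact line either. Nor can a regularisation that is removed at bounded energy.

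\begin{cor}\label{cor:limit}
Let $d=1$, let $\Omega$ be bounded and let $n\ge3$. Let $\vartheta_k\ge0$ be continuous mobilities converging to $s^n$ locally uniformly on $[0,\infty)$. Let $h^k$ be weak solutions for $\vartheta_k$ such that the quantity in \eqref{eq:finite-dissipation} is bounded in $k$, and $h^k(0)\to\bar h$ uniformly. Then $h^k\to0$ uniformly on $[0,T]\times(\Omega\setminus\supp\bar h)$.
\end{cor}

For slip models with zero contact angle, the steep droplets of Section~\ref{sec:method} are controlled by the dissipation. A simpler argument with fixed labels then gives a rate.

\begin{mainthm}\label{thm:C}
Let $d=1$, $\Omega=\R$ and $\vartheta(s)=s^3+\lambda^{3-k}s^k$, with $1\le k<3$ and $0<\lambda\le1/2$. Let $h$ be a weak solution such that $h(t)\in C_c^1(\R)$ for almost every $t$, $h(0)=0$ on $(0,\infty)$, and
\[
    \sup_t\|h(t)\|_{H^1}^2+\iint_{\{h>0\}}\vartheta(h)h_{xxx}^2\,dx\,dt\le E\,.
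\]
Then there is a constant $C=C(E,k)$ such that, for all $t\in[0,T]$,
\[
    \int_{r(t)}^\infty h(t,x)\,dx\le\lambda\,,\qquad\text{where}\quad r(t)=C\biggl[\Bigl(\frac t{\log(1/\lambda)}\Bigr)^{2/5}+\frac{t^{1/2}}{\log(1/\lambda)}\biggr].
\]
\end{mainthm}

The time scale $\log(1/\lambda)$ is the one found in \cite{GO} for the measure of the apparent support. Theorem~\ref{thm:C} complements that result with a bound on the location of the mass.

Our results concern the support, so they do not exclude the appearance or disappearance of isolated zeros inside it. The proof relies on the cumulative distribution function, and we leave open the case of non-radial solutions in dimension $d\ge2$.

\medskip

Section~\ref{sec:estimates} contains the estimates on curves of finite action, and Section~\ref{sec:particle} the construction of the particle. The main results are proved in Section~\ref{sec:support}.

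\section{A priori estimates for curves of finite action}\label{sec:estimates}

In this section and the next, $n\ge3$ and $(h,j)\in\CE_\omega(0,T)$ has finite action. We fix an interval $K=[\alpha,\beta]\subset\Omega$ and $r_0\in(0,1]$ such that $K':=[\alpha-r_0,\beta+r_0]\subset\Omega$. After multiplying $\omega$ and $j$ by the same constant, we may assume that
\[
    0<\omega_0\le\omega\le1\qquad\text{on $K'$}\,.
\]
Both $h$ and $Z$ are uniformly continuous on $[0,T]\times K'$. For an interval of heights $B\subset(0,\infty)$ we set
\[
    \calD_B(t):=\int_{\{x\in K':\,h(t,x)\in B\}}e(t,x)\,dx\,,\qquad\calA_B:=\int_0^T\calD_B(t)\,dt\,,
\]
and we omit the subscript when $B=(0,\infty)$. Since $\calA<\infty$, dominated convergence gives
\begin{equation}\label{eq:small-action}
    \lim_{\sigma\to0}\calA_{(0,\sigma]}=0\,.
\end{equation}
Moreover, the sum of $\calA_{[\eta/4,4\eta]}$ over $\eta=2^{-m}$, $m\ge1$, is at most $5\calA$. As the harmonic series diverges,
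\begin{equation}\label{eq:good-level}
    \liminf_{\eta\to0}\;\log(1/\eta)\,\calA_{[\eta/4,4\eta]}=0\,.
\end{equation}
Constants $c,C>0$ depend only on $n$ and on $\omega|_{K'}$. Constants $C_\eps$ may also depend on $\eps$, $r_0$ and $h$, but never on $\eta$.

\subsection{The cost of deforming a cell}

The first estimate bounds the change of the film in a cell by the action spent in that cell. Its proof is given in Appendix~\ref{app:cell}.

\begin{lemma}\label{lem:cell}
Let $I=[y-\ell,y+\ell]\subset K'$ with $0<\ell\le1$, let $0\le t<t'\le T$, and suppose that $H/4\le h\le2H$ on $[t,t']\times I$ for some $H>0$. Set $A:=\int_t^{t'}\!\int_Ie\,dx\,ds$. Then
\[
    \frac{\max_I|h(t')-h(t)|}H+\frac{|Z(t',y)-Z(t,y)|}{H\ell}\le C\biggl(\frac{A\ell}{H^2}\,\max\Bigl\{1,\frac{(t'-t)H^n}{\ell^4}\Bigr\}\biggr)^{1/2}.
\]
\end{lemma}

\subsection{Estimates at a fixed time}

A strongly convex piece of a thin film must soon lose its curvature, and this costs dissipation.

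\begin{lemma}\label{lem:neck}
For every $\sigma\in(0,1]$ there is $\kappa_\sigma>0$ with the following property. For almost every $t$, and every $x\in K$ with $0<h(t,x)\le\sigma/2$ and $h_{xx}(t,x)\ge\kappa_\sigma$,
\[
    h(t,x)^{n-1/2}\,h_{xx}(t,x)^{5/2}\le C\,\calD_{(0,\sigma]}(t)\,.
\]
\end{lemma}

\begin{proof}
Choose $r\in(0,r_0]$ such that, for all $t$, the oscillation of $h(t)$ on subintervals of $K'$ of length $r$ is less than $\sigma/2$. Set $\kappa_\sigma:=4\sigma/r^2$. We drop the variable $t$ and write $\kappa:=h_{xx}(x)$. Note that $h<\sigma$ on $[x-r,x+r]$. By symmetry we may assume that $h_x(x)\ge0$.

As long as $h_{xx}>\kappa/2$ on $[x,x+s)$, we have
\[
    h(x+s)\ge h(x)+\kappa s^2/4>0\,.
\]
This cannot hold for $s=r$, since $\kappa r^2/4\ge\sigma$. Hence there is a first $s_*\in(0,r)$ with $h_{xx}(x+s_*)=\kappa/2$. By the Cauchy--Schwarz inequality,
\[
    \frac{\kappa^2}4=\Bigl(\int_x^{x+s_*}h_{xxx}\Bigr)^2\le\calD_{(0,\sigma]}\int_0^\infty\frac{ds}{(h(x)+\kappa s^2/4)^n}=C\,\calD_{(0,\sigma]}\,h(x)^{1/2-n}\kappa^{-1/2}\,.\qedhere
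\]
\end{proof}

To control slopes we use the quantity
\begin{equation}\label{eq:Q}
    Q:=hh_{xx}-\tfrac12h_x^2\,,\qquad\text{which satisfies}\qquad Q_x=hh_{xxx}\,,\qquad\bigl(\sqrt h\bigr)_{xx}=\frac Q{2h^{3/2}}\,.
\end{equation}

\begin{lemma}\label{lem:concave}
Let $g$ be a positive $C^2$ function on an interval $J$, with $gg''-\frac12(g')^2\le-S^2$ for some $S>0$. Then
\[
    \bigl|\{x\in J:\,g(x)\le s\}\bigr|\le Cs/S\qquad\text{for every $s>0$}\,,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The function $u=\sqrt g$ satisfies $u''\le-S^2/(2u^3)$, so it is concave. For $b>0$, the set $\{b\le u\le2b\}$ therefore consists of at most two intervals, on which $u''\le-S^2/(16b^3)$. Take a segment of length $l$ in one of them. The value of $u$ at its midpoint exceeds the mean of the values at its ends by at least $S^2l^2/(128b^3)$, and by at most $b$. Thus $l\le12b^2/S$. We conclude by summing over $b=2^{-m}\sqrt s$, $m\ge1$.
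\end{proof}

The next lemma bounds the slope at points that are connected to a thicker part of the film.

\begin{lemma}\label{lem:edge}
Let $0<\eps\le1/4$, $0<\eta\le\eps/100$ and $L:=\log(1/\eta)$. For almost every $t$ the following holds. If $x_0<x_1$ are points of $K$ such that
\[
    h(t,x_0)\ge\eps/8\qquad\text{and}\qquad\eta/4\le h(t,\cdot)\le\eps\quad\text{on $[x_0,x_1]$}\,,
\]
then
\[
    \eta^{n-3}\,|h_x(t,x_1)|\le C_\eps\,L^{1/5}\bigl(1+\calD(t)\bigr)\,.
\]
\end{lemma}

\begin{proof}
We drop the variable $t$. By uniform continuity, $\eps/16\le h\le2\eps$ on a subinterval of $K'$ centred at $x_0$, whose length does not depend on $t$, $x_0$ or $\eta$. On this interval,
\[
    \|h\|_{C^2}\le C_\eps\bigl(\|h\|_{L^\infty}+\|h_{xxx}\|_{L^2}\bigr)\le C_\eps(1+\calD)^{1/2}\,.
\]
Hence $|Q(x_0)|\le C_\eps(1+\calD)$.

Suppose that $Q(x_1)<-2|Q(x_0)|$, and write $Q(x_1)=-2S^2$ with $S>0$. Then $Q(x_0)>-S^2$. So there is $x_2\in(x_0,x_1)$ such that $Q(x_2)=-S^2$ and $Q\le-S^2$ on $J=[x_2,x_1]$. The values of $h$ on $J$ are covered by at most $CL$ dyadic intervals, and Lemma~\ref{lem:concave} gives $\int_Jh^{-1}dx\le CL/S$. By \eqref{eq:Q} and $n\ge3$,
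\[
    S^4=\Bigl(\int_Jhh_{xxx}\,dx\Bigr)^2\le\calD\int_Jh^{2-n}\,dx\le C\,\calD\,\eta^{3-n}\,\frac LS\,.
\]
In all cases we have therefore shown that
\[
    -Q(x_1)\le C_\eps(1+\calD)+C\bigl(\eta^{3-n}L\,\calD\bigr)^{2/5}\,.
\]
On the other hand, Lemma~\ref{lem:neck} with $\sigma=1$ yields
\[
    h(x_1)h_{xx}(x_1)\le\kappa_1+C\bigl(\eta^{3-n}\calD\bigr)^{2/5}\,.
\]
Since $h_x^2=2hh_{xx}-2Q$ and $L\ge1$, we obtain
\[
    |h_x(x_1)|\le C_\eps(1+\calD)^{1/2}+C\bigl(\eta^{3-n}L\,\calD\bigr)^{1/5}\,.
\]
The assertion follows on multiplying by $\eta^{n-3}\le1$.
\end{proof}

\section{A deterministic particle for the contact line}\label{sec:particle}

Let $W$ be a primitive of $\omega$. For $\eps>0$ we define the continuous functions
\[
    P_\eps(t,x):=W(x)-\frac{Z(t,x)}\eps\,,\qquad Y_\eps(t):=\min_{x\in K}P_\eps(t,x)\,,
\]
and we note that
\begin{equation}\label{eq:Px}
    \partial_xP_\eps=\omega\Bigl(1-\frac h\eps\Bigr)\,,\qquad\text{so that}\qquad|\partial_xP_\eps|\le1\quad\text{at points of $K'$ where $h\le2\eps$}\,.
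\end{equation}
The result of this section is that $Y_\eps$ is almost constant, as long as the ends of $K$ are far from being minimisers.

\begin{thm}\label{thm:front}
For every $\delta>0$ there is $\eps_0>0$ with the following property. If $0<\eps\le\eps_0$, $[s_0,s_1]\subset[0,T]$ and
\begin{equation}\label{eq:gap}
    \min\{P_\eps(t,\alpha),P_\eps(t,\beta)\}\ge Y_\eps(t)+\delta\qquad\text{for all $t\in[s_0,s_1]$}\,,
\end{equation}
then $|Y_\eps(s_1)-Y_\eps(s_0)|\le\delta$.
\end{thm}

The statement is unaffected by adding constants to $W$ or $Z$. Since $\delta$ is arbitrary, it is also unaffected by the normalisation of $\omega$.

For the rest of the section we fix $\delta>0$, set $\gamma:=1/100$, and take positive parameters with
\begin{equation}\label{eq:parameters}
    \sigma\le1\,,\qquad\eps\le\min\Bigl\{\frac\sigma4,\frac\delta4,r_0,\frac1{\kappa_\sigma}\Bigr\}\,,\qquad\eta\le\frac{\omega_0\,\eps}{100}\,.
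\end{equation}
We assume \eqref{eq:gap}, write $P=P_\eps$ and $L=\log(1/\eta)$, and define
\begin{equation}\label{eq:U}
    U(t):=\min_{x\in K}\Bigl\{P(t,x)+\max\{h(t,x),\eta\}\Bigr\}\,.
\end{equation}

\subsection{The particle and its cell}

Fix $t\in[s_0,s_1]$. The {\em particle} is any minimiser $y$ in \eqref{eq:U}, and its height is $H:=h(t,y)$.

\begin{lemma}\label{lem:height}
We have $Y_\eps(t)\le U(t)\le Y_\eps(t)+\eps$ and $\eta\le H\le\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, the function $P(t,\cdot)$ attains its minimum over $K$ at an interior point, and there $h=\eps$ by \eqref{eq:Px}. This proves the bounds on $U$. It follows that
\[
    Y_\eps(t)+H\le P(t,y)+\max\{H,\eta\}\le Y_\eps(t)+\eps\,.
\]
Hence $H\le\eps$, and $y$ is an interior point of $K$ by \eqref{eq:gap}. If $H<\eta$, the function minimised in \eqref{eq:U} would equal $P+\eta$ near $y$. It would then be strictly increasing near $y$, which is impossible.
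\end{proof}

The {\em cell} of the particle is $I:=[y-\ell,y+\ell]$, where
\[
    \ell:=\max\Bigl\{r\in(0,\gamma H]:\ |h(t,\cdot)-H|\le H/2\ \text{on $[y-r,y+r]$}\Bigr\}\,.
\]
By \eqref{eq:Px}, we have $P(t,\cdot)\le Y_\eps(t)+2\eps$ on $I$. Thus $I$ contains neither $\alpha$ nor $\beta$, and so $I\subset K$. The minimality of $y$ and \eqref{eq:Px} now give
\begin{equation}\label{eq:cone}
    \max\{h(t,x),\eta\}\ge H-\ell\ge(1-\gamma)H\qquad\text{for all $x\in I$}\,.
\end{equation}
We say that the cell is
\begin{itemize}
    \item {\em flat} if $\ell=\gamma H$;
    \item a {\em neck} if $\ell<\gamma H$ and $\min_Ih(t)>\eta-\gamma H$;
    \item an {\em edge} if $\ell<\gamma H$ and $\min_Ih(t)\le\eta-\gamma H$.
\end{itemize}
For necks and edges, the maximality of $\ell$ implies that
\begin{equation}\label{eq:exit}
    |h(t,y-\ell)-H|=H/2\qquad\text{or}\qquad|h(t,y+\ell)-H|=H/2\,.
\end{equation}

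\begin{lemma}\label{lem:shape}
\leavevmode
\begin{enumerate}[label=(\roman*)]
    \item If the cell is a neck, then $h(t,y-\ell)-2h(t,y)+h(t,y+\ell)\ge(\frac12-2\gamma)H$.
    \item If the cell is an edge, then $H\le2\eta$, and there is $x_0\in[\alpha,y-\ell)$ such that
    \[
        h(t,x_0)=\eps/4\,,\qquad\eta\le h(t,\cdot)\le\eps/4\quad\text{on $[x_0,y]$}\,.
    \]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:cone}, on a neck we have $h\ge\max\{h,\eta\}-\gamma H\ge(1-2\gamma)H$. By \eqref{eq:exit}, $h$ therefore equals $3H/2$ at one end of $I$, and the claim follows.

(ii) Applying \eqref{eq:cone} at a point where $h\le\eta$, we find $(1-\gamma)H\le\eta$. Hence $H\le2\eta$, and $h(t)\le3\eta<\eps/4$ on $I$. If $h(t)<\eps/4$ on all of $[\alpha,y]$, then $P(t,\alpha)<P(t,y)\le Y_\eps(t)+\eps$ by \eqref{eq:Px}, contrary to \eqref{eq:gap}. So there is a largest $x_0\in[\alpha,y]$ with $h(t,x_0)=\eps/4$, and $x_0<y-\ell$. For $x\in[x_0,y)$ we have $h(t,x)\le\eps/4$ and $P(t,x)<P(t,y)$. The minimality of $y$ gives $\max\{h(t,x),\eta\}>H\ge\eta$, i.e.\ $h(t,x)>\eta$.
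\end{proof}

\subsection{One step of the particle}

Choose $\tau_\eps>0$ such that $|h(s,x)-h(s',x)|\le\eps/8$ whenever $x\in K$ and $|s-s'|\le\tau_\eps$. Let $t<s_1$. We keep $y$, $H$, $\ell$ and, for an edge, $x_0$ as defined at time $t$. Let $t'$ be the first time after $t$ at which one of the following events occurs:
\begin{enumerate}[label=(T\arabic*)]
    \item the cell is deformed, in the sense that
    \[
        \frac{\max_I|h(t')-h(t)|}H+\frac{|Z(t',y)-Z(t,y)|}{H\ell}=\gamma\,;
    \]
    \item the cell is an edge and $\min_{[x_0,y]}h(t')=\eta/4$;
    \item the cell is an edge and $t'=t+\tau_\eps$;
    \item $t'=s_1$.
\end{enumerate}
By continuity, the left-hand side in (T1) is at most $\gamma$ up to time $t'$. In particular,
\begin{equation}\label{eq:during}
    |h(s,x)-h(t,x)|\le\gamma H\,,\qquad H/4<h(s,x)<2H\qquad\text{for $(s,x)\in[t,t']\times I$}\,,
\end{equation}
and
\begin{equation}\label{eq:flux}
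    |P(t',y)-P(t,y)|\le\gamma\ell H/\eps\le\gamma\ell\,.
\end{equation}

\begin{lemma}\label{lem:increment}
For every cell, $U(t')-U(t)\le H$. For an edge, $U(t')-U(t)\le2\ell$. If {\rm(T2)} occurs, then $U(t')\le U(t)$.
\end{lemma}

\begin{proof}
Recall that $U(t)=P(t,y)+H$. The first bound follows from \eqref{eq:during} and \eqref{eq:flux} by using $y$ as a competitor for $U(t')$.

An edge contains a point $y'$ with $h(t,y')\le\eta-\gamma H$, and then $h(t',y')\le\eta$ by \eqref{eq:during}. From \eqref{eq:Px} and \eqref{eq:flux} we obtain
\[
    U(t')\le P(t',y')+\eta\le P(t',y)+\ell+H\le U(t)+2\ell\,.
\]

If (T2) occurs, let $x'\in[x_0,y]$ satisfy $h(t',x')=\eta/4$. Since $H\ge\eta$, it follows from \eqref{eq:during} that $x'<y-\ell$. Since $t'-t\le\tau_\eps$, we have $h(t')\le\eps/2$ on $[x_0,y]$, and so $\partial_xP(t',\cdot)\ge\omega_0/2$ there. Using \eqref{eq:flux}, $H\le2\eta$ and \eqref{eq:parameters}, we conclude that
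\[
    U(t')\le P(t',x')+\eta\le P(t',y)-\frac{\omega_0\ell}2+H\le U(t)+\ell\Bigl(\frac{2\gamma\eta}\eps-\frac{\omega_0}2\Bigr)\le U(t)\,.\qedhere
\]
\end{proof}

We now show that each deformation is paid for by the action.

\begin{lemma}\label{lem:step}
Suppose that {\rm(T1)} occurs, and set
\[
    \tau:=t'-t\,,\qquad a_\sigma:=\int_t^{t'}\calD_{(0,\sigma]}\,ds\,,\qquad b_\eta:=\int_t^{t'}\calD_{[\eta/4,4\eta]}\,ds\,.
\]
Then
\[
    U(t')-U(t)\le C\bigl(a_\sigma+\sqrt{\tau a_\sigma}\,\bigr)+C_\eps\Bigl(L^{1/5}\,b_\eta\int_t^{t'}(1+\calD)\,ds\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the integral of $e$ over $[t,t']\times I$. By \eqref{eq:during} and \eqref{eq:parameters}, we have $h\le2\eps\le\sigma/2$ on this set, and so $A\le a_\sigma$. Lemma~\ref{lem:cell} applies, with left-hand side equal to $\gamma$.

If $\tau\le\ell^4/H^n$, it gives $H^2/\ell\le CA$. As $\ell\le H$, we find $H\le Ca_\sigma$, and the claim follows from Lemma~\ref{lem:increment}. We may therefore assume that
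\begin{equation}\label{eq:long}
    \tau>\frac{\ell^4}{H^n}\,,\qquad\text{in which case Lemma~\ref{lem:cell} gives}\qquad\ell^3H^{2-n}\le CA\tau\,.
\end{equation}

{\em Flat cells.} Here $\ell=\gamma H$. Since $H\le1$ and $n\ge3$, we obtain $H^2\le H^{5-n}\le C\tau a_\sigma$.

{\em Necks.} By Lemma~\ref{lem:shape}(i) and \eqref{eq:during}, for every $s\in[t,t']$,
\[
    h(s,y-\ell)-2h(s,y)+h(s,y+\ell)\ge\bigl(\tfrac12-6\gamma\bigr)H\ge H/4\,.
\]
For almost every such $s$ there is thus a point of $I$ at which
\[
    h_{xx}\ge\frac H{4\ell^2}\ge\frac1{4\gamma^2H}\ge\frac1\eps\ge\kappa_\sigma\,.
\]
Lemma~\ref{lem:neck} yields $\calD_{(0,\sigma]}(s)\ge cH^{n+2}/\ell^5$. We integrate in time and use the lower bound on $\tau$ in \eqref{eq:long}, to find $a_\sigma\ge cH^2/\ell\ge cH$.

{\em Edges.} By \eqref{eq:exit} and \eqref{eq:during}, for almost every $s\in[t,t']$ there is $x_1\in I$ with $|h_x(s,x_1)|\ge H/(4\ell)$. The events (T2) and (T3) do not occur before $t'$. Together with Lemma~\ref{lem:shape}(ii) and \eqref{eq:during}, this shows that $h(s,x_0)\ge\eps/8$ and $\eta/4\le h(s,\cdot)\le\eps$ on $[x_0,x_1]$. Since $H\le2\eta$, Lemma~\ref{lem:edge} gives
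\[
    \frac{H^{n-2}}\ell\le C_\eps L^{1/5}\bigl(1+\calD(s)\bigr)\qquad\text{for almost every $s\in[t,t']$}\,.
\]
Moreover, $\eta/4\le h\le4\eta$ on $[t,t']\times I$, so that $A\le b_\eta$. From \eqref{eq:long} we obtain
\[
    \ell^2\le CA\,\tau\,\frac{H^{n-2}}\ell\le C_\eps L^{1/5}\,b_\eta\int_t^{t'}(1+\calD)\,ds\,.
\]

In each of the three cases, Lemma~\ref{lem:increment} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:front}}

Starting from $t_0:=s_0$, we define $t_{i+1}:=t_i'$ as long as $t_i<s_1$, with a new particle and a new cell at each step. The procedure reaches $s_1$ after finitely many steps. Indeed, $H\ge\eta$ at every step, so the uniform continuity of $h$ bounds $\ell$ from below, independently of $i$. The uniform continuity of $h$ and $Z$ then bounds from below the time needed for any of (T1)--(T3) to occur.

We now add up the increments of $U$, using Lemma~\ref{lem:increment} for the steps of type (T2)--(T4). Steps ending with (T2) do not increase $U$. At most $T/\tau_\eps$ steps end with (T3), and each contributes at most $2\ell\le\eta$. One step ends with (T4), and it contributes at most $\eps$. All remaining steps are covered by Lemma~\ref{lem:step}. Their time intervals do not overlap, so the Cauchy--Schwarz inequality and Lemma~\ref{lem:height} give
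\begin{align*}
    Y_\eps(s_1)-Y_\eps(s_0)&\le U(s_1)-U(s_0)+\eps\\
    &\le C\Bigl(\calA_{(0,\sigma]}+\sqrt{T\calA_{(0,\sigma]}}\Bigr)+2\eps+\frac{T\eta}{\tau_\eps}+C_\eps\Bigl(L^{1/5}\calA_{[\eta/4,4\eta]}\,(T+\calA)\Bigr)^{1/2}.
\end{align*}
The left-hand side does not depend on $\eta$. By \eqref{eq:good-level}, the last two terms tend to zero along a sequence $\eta\to0$. By \eqref{eq:small-action}, we can fix $\sigma$ such that the first term is at most $\delta/2$. For every $\eps$ as in \eqref{eq:parameters} we then have $Y_\eps(s_1)-Y_\eps(s_0)\le\delta$.

The pair $(h(T-t),-j(T-t))$ also has finite action. Applying the same argument to it gives the opposite inequality.\hfill\qedsymbol

\section{Conservation of the support and vanishing slip}\label{sec:support}

\subsection{Curves of finite action and weak solutions}

We first deduce from Theorem~\ref{thm:front} that dry intervals stay dry for a short time, both in the future and in the past.

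\begin{lemma}\label{lem:dry}
Let $n\ge3$, let $(h,j)\in\CE_\omega(0,T)$ have finite action, and let $t_0\in[0,T]$. Let $G=(a,b)$ be a connected component of $\Omega\setminus\supp h(t_0)$. Then there is a neighbourhood $J$ of $t_0$ in $[0,T]$ such that $h=0$ on $J\times G$.
\end{lemma}

\begin{proof}
We subtract a constant from $Z$ so that $Z(t_0,\cdot)=0$ on $G$. If $a=\inf\Omega$, then $Z\ge0$ at all times. If $b=\sup\Omega$, then $Z\le0$ at all times, by conservation of mass.

If $a\in\Omega$, then $Z(t_0,x)<0$ for all $x<a$, because $G$ is a component. In this case we fix $\alpha\in\Omega$ with $\alpha<a$. Likewise, if $b\in\Omega$, we fix $\alpha'\in\Omega$ with $\alpha'>b$, so that $Z(t_0,\alpha')>0$. We choose $\mu>0$ and an interval $J\ni t_0$, relatively open in $[0,T]$, on which $Z(\cdot,\alpha)\le-\mu$ and $Z(\cdot,\alpha')\ge\mu$, whenever these points are defined. It suffices to show that $Z=0$ on $J\times G$.

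Suppose that this is false. Then there is $[a',b']\subset G$ such that the continuous function
\[
    N(t):=\max_{x\in[a',b']}|Z(t,x)|
\]
does not vanish identically on $J$. As $N(t_0)=0$, for every small $z>0$ there is $t_z\in J$ such that $N(t_z)=z$, and $N\le z$ on the closed interval $J_z$ with endpoints $t_0$ and $t_z$. Since $Z$ is non-decreasing in $x$, either $Z(t_z,a')=-z$ or $Z(t_z,b')=z$. After a reflection in $x$ if necessary, we may assume that
\begin{equation}\label{eq:crossed}
    Z(t_z,a')=-z\qquad\text{along a sequence $z\to0$}\,.
\end{equation}
In particular $a\in\Omega$.

We apply Theorem~\ref{thm:front} with
\[
    K=[\alpha,a']\,,\qquad W(a)=0\,,\qquad w:=\tfrac12W(a')>0\,,\qquad\delta:=w/10\,,
\]
and with each of the two values $\eps\in\{z/w,\,2z/w\}$. For small $z$ and all $t\in J_z$,
\begin{equation}\label{eq:ends}
    P_\eps(t,a')\ge2w-z/\eps\ge w\,,\qquad P_\eps(t,\alpha)\ge W(\alpha)+\mu/\eps\ge w\,.
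\end{equation}
At time $t_0$ we have $Y_\eps(t_0)\le P_\eps(t_0,a)=0$. Moreover $P_\eps(t_0,\cdot)\ge W$ on $K$, and $P_\eps(t_0,\cdot)\to\infty$ uniformly on compact subsets of $[\alpha,a)$ as $\eps\to0$. Hence $-\delta\le Y_\eps(t_0)\le0$ for small $z$.

By \eqref{eq:ends}, condition \eqref{eq:gap} holds at every $t\in J_z$ with $Y_\eps(t)\le w/2$. Suppose that $Y_\eps$ reached the value $w/2$ in $J_z$. We could then apply Theorem~\ref{thm:front} between $t_0$ and the nearest time at which this happens, and we would obtain $w/2\le\delta$, which is false. Therefore \eqref{eq:gap} holds on all of $J_z$, and
\[
    |Y_{z/w}(t_z)|\le2\delta\,,\qquad|Y_{2z/w}(t_z)|\le2\delta\,.
\]
On the other hand, $Z(t_z,\cdot)\le-z$ on $K$ by \eqref{eq:crossed}, so that
\[
    P_{z/w}(t_z,x)-P_{2z/w}(t_z,x)=-\frac w{2z}\,Z(t_z,x)\ge\frac w2=5\delta\qquad\text{for all $x\in K$}\,.
\]
Thus $Y_{z/w}(t_z)-Y_{2z/w}(t_z)\ge5\delta$, a contradiction.
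\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:B}}
Let $G_0\subset\Omega$ be a non-empty open interval. The set of times at which $h$ vanishes on $G_0$ is closed, by continuity. It is open in $[0,T]$ by Lemma~\ref{lem:dry}, applied to the component that contains $G_0$. So it is either empty or equal to $[0,T]$. Hence $\Omega\setminus\supp h(t)$ does not depend on $t$.\hfill\qedsymbol

\subsubsection{Proof of Theorem~\ref{thm:A}}
If $d=1$, then $e=2h^nh_{xxx}^2$ on $\{h>0\}$. The action is finite by \eqref{eq:finite-dissipation}, and Theorem~\ref{thm:B} applies.

If $d\ge2$, set $p:=(d-1)/3$, $g:=x^ph$ and $\tilde\omega:=x^{2p}$. Then $\tilde\omega g=x^{d-1}h$, so $(g,j)\in\CE_{\tilde\omega}(0,T)$. On $\{h>0\}$ we compute
\[
    g_{xxx}=x^p\Bigl((\Delta h)_x+\frac{3p^2}{x^2}\,h_x+\frac{p(p-1)(p-2)}{x^3}\,h\Bigr)\,.
\]
For compact $K\subset\Omega$, the function $h$ is bounded on $[0,T]\times K$, and there
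\[
    \frac{j^2}{g^n}+g^ng_{xxx}^2\le C_K\bigl(h^n|(\Delta h)_x|^2+h_x^2+1\bigr)\qquad\text{wherever $h>0$}\,.
\]
The right-hand side is integrable by \eqref{eq:finite-dissipation}. Theorem~\ref{thm:B} applies to $(g,j)$, and $g$ has the same support as $h$.\hfill\qedsymbol

\subsection{Vanishing slip}

\subsubsection{Proof of Corollary~\ref{cor:limit}}
By conservation of mass, $h^k$ is bounded in $L^\infty(0,T;H^1(\Omega))$. Write the fluxes as $j^k=\sqrt{\vartheta_k(h^k)}\,v^k$, where $v^k=\sqrt{\vartheta_k(h^k)}\,h^k_{xxx}$ on $\{h^k>0\}$ and $v^k=0$ elsewhere. The functions $v^k$ are bounded in $L^2$, and so $\partial_th^k$ is bounded in $L^2(0,T;H^{-1}(\Omega))$. By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence along which $h^k\to h$ uniformly and $v^k\rightharpoonup v$ in $L^2$.

Then $j^k\rightharpoonup j:=h^{n/2}v$, and $(h,j)\in\CE_1(0,T)$. On compact subsets of $\{h>0\}$, the functions $h^k_{xxx}$ are bounded in $L^2$ for large $k$. Hence $v=h^{n/2}h_{xxx}$ on $\{h>0\}$, and $(h,j)$ has finite action. By Theorem~\ref{thm:B}, $h$ vanishes on $[0,T]\times(\Omega\setminus\supp\bar h)$. As this holds for every limit point, the claim follows.\hfill\qedsymbol

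\subsubsection{Proof of Theorem~\ref{thm:C}}
In this proof $\Lambda:=\log(1/\lambda)$, constants depend only on $E$ and $k$, and
\[
    D(t):=\int_{\{h(t)>0\}}\vartheta(h)h_{xxx}^2\,dx\,,\qquad S(t):=\max_x|h_x(t,x)|\,.
\]
We first show that
\begin{equation}\label{eq:slope-slip}
    S(t)^5\le C\Lambda\,D(t)\qquad\text{for almost every $t$}\,.
\end{equation}
Assume that $S>0$, and that it is attained at $x_1$. Then $h(x_1)>0$, $h_{xx}(x_1)=0$ and $Q(x_1)=-S^2/2$, with $Q$ as in \eqref{eq:Q}. Let $J=[x_1,x_2)$ be the maximal interval of this form on which $h>0$ and $Q<-S^2/4$. It is bounded, since $h$ has compact support. Lemma~\ref{lem:concave} gives $|J\cap\{h\le s\}|\le Cs/S$ for all $s>0$. If $h(x_2)=0$, then $h(x)=o(x_2-x)$ because $h$ is non-negative and $C^1$, and this contradicts the last bound as $s\to0$. Thus $h(x_2)>0$ and $Q(x_2)=-S^2/4$. Summing over dyadic numbers $s\le2\|h\|_{L^\infty}\le C$, we obtain
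\[
    \frac{S^4}{16}\le D\int_J\frac{h^2}{\vartheta(h)}\,dx\le\frac{CD}S\sum_s\frac{s^3}{\vartheta(s)}\le\frac{CD}S\sum_s\min\bigl\{1,(s/\lambda)^{3-k}\bigr\}\le\frac{C\Lambda D}S\,,
\]
which is \eqref{eq:slope-slip}.

Now let $M(t,x):=\int_x^\infty h(t)\,dx'$. Then $\partial_tM=j$, and $h^2\le2SM$ by the bound on the slope. We average the positions of the particles with labels $M\in[\lambda^2,\lambda]$ by setting
\[
    Y(t):=\int_0^\infty\Psi(M(t,x))\,dx\,,\qquad\Psi(z):=\frac1\Lambda\int_{[0,z]\cap[\lambda^2,\lambda]}\frac{dz'}{z'}\,.
\]
We have $Y(0)=0$, and $M(\cdot,x)$ is absolutely continuous for almost every $x$. Hence
\[
    Y(t)\le\frac1\Lambda\int_0^t\!\!\int_{\{\lambda^2\le M\le\lambda\}}\frac{|j|}M\,dx\,ds\le\frac1\Lambda\int_0^tD^{1/2}\Bigl(\int_{\{\lambda^2\le M\le\lambda\}}\frac{\vartheta(h)}{M^2}\,dx\Bigr)^{1/2}ds\,.
\]
Since $1\le k<3$, we have $\vartheta(h)\le2h(h^2+\lambda^2)\le2h(2SM+\lambda^2)$. The change of variables $z=M(s,x)$ bounds the inner integral by $4S\Lambda+2$. By \eqref{eq:slope-slip} and H\"older's inequality,
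\[
    Y(t)\le C\int_0^t\bigl(\Lambda^{-2/5}D^{3/5}+\Lambda^{-1}D^{1/2}\bigr)\,ds\le C\bigl((t/\Lambda)^{2/5}+t^{1/2}/\Lambda\bigr)=r(t)\,.
\]
If $x>0$ and $M(t,x)\ge\lambda$, then $\Psi(M(t,\cdot))=1$ on $(0,x)$, and so $x\le Y(t)$. Thus $M(t,x)<\lambda$ for all $x>r(t)$, which proves the theorem.\hfill\qedsymbol

\appendix

\section{Proof of Lemma~\ref{lem:cell}}\label{app:cell}

Set $\Theta:=(t'-t)H^n/\ell^4$. For $(s,\xi)\in[0,\Theta]\times[-1,1]$ we define
\[
    g(s,\xi):=\frac1H\,h\Bigl(t+\frac{\ell^4}{H^n}s,\,y+\ell\xi\Bigr)\,,\qquad q(s,\xi):=\frac{\ell^3}{H^{n+1}}\,j\Bigl(t+\frac{\ell^4}{H^n}s,\,y+\ell\xi\Bigr)\,,
\]
and $\hat\omega(\xi):=\omega(y+\ell\xi)$. Then $\hat\omega\,\partial_sg+\partial_\xi q=0$, and $\|1/\hat\omega\|_{C^1}\le C$. Since $1/4\le g\le2$,
\[
    B:=\int_0^\Theta\!\!\int_{-1}^1\bigl(q^2+g_{\xi\xi\xi}^2\bigr)\,d\xi\,ds\le C\,\frac{A\ell}{H^2}\,.
\]

Fix $\xi_0\in[-1,0]$; the case $\xi_0\in[0,1]$ is symmetric. Choose $\zeta\in C_c^\infty(0,1)$ with integral one and with vanishing first and second moments. For $0<r\le1$ set
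\[
    g_r(s):=\frac1r\int g(s,\xi)\,\zeta\Bigl(\frac{\xi-\xi_0}r\Bigr)\,d\xi\,.
\]
By continuity, $g_r(s)\to g(s,\xi_0)$ as $r\to0$, for every $s$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
    |g_r(s)-g(s,\xi_0)|\le Cr^{5/2}\,\|g_{\xi\xi\xi}(s)\|_{L^2(-1,1)}\qquad\text{for almost every $s$}\,.
\end{equation}
Testing the continuity equation with the kernel divided by $\hat\omega$, we also find
\begin{equation}\label{eq:time}
    |g_r(s)-g_r(s')|\le Cr^{-3/2}\,|s-s'|^{1/2}B^{1/2}\qquad\text{for all $s,s'\in[0,\Theta]$}\,.
\end{equation}

Let $\rho_m:=2^{-m}\min\{1,\Theta\}^{1/4}$ for $m\ge0$. For each $m$, choose a time in $(0,\rho_m^4)$ at which \eqref{eq:taylor} holds and $\|g_{\xi\xi\xi}\|_{L^2}^2\le B/\rho_m^4$. We compare $g_{\rho_m}$ with $g_{\rho_{m+1}}$ at that time by \eqref{eq:taylor}, and we return to time $0$ by \eqref{eq:time}. This gives
\[
    |g_{\rho_m}(0)-g_{\rho_{m+1}}(0)|\le C\bigl(\rho_m^{5/2}\rho_m^{-2}+\rho_m^{-3/2}\rho_m^2\bigr)B^{1/2}\le C\rho_m^{1/2}B^{1/2}\,.
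\]
Summing over $m$, we obtain $|g(0,\xi_0)-g_{\rho_0}(0)|\le CB^{1/2}$. The same bound holds at time $\Theta$, by choosing the times in $(\Theta-\rho_m^4,\Theta)$. Finally, \eqref{eq:time} gives
\[
    |g_{\rho_0}(\Theta)-g_{\rho_0}(0)|\le C\rho_0^{-3/2}\Theta^{1/2}B^{1/2}\le C\bigl(B\max\{1,\Theta\}\bigr)^{1/2}\,.
\]
Altogether,
\[
    \max_I|h(t')-h(t)|\le CH\bigl(B\max\{1,\Theta\}\bigr)^{1/2}\,.
\]

It remains to estimate $Z(t',\cdot)-Z(t,\cdot)$. Since $\partial_tZ=-j$, its mean over $I$ equals $-\frac{H\ell}2\iint q\,d\xi\,ds$, which is at most $H\ell(\Theta B)^{1/2}$ in absolute value. Its derivative is $\omega\,(h(t')-h(t))$, so its value at $y$ differs from the mean by at most $\ell\max_I|h(t')-h(t)|$. This completes the proof.\hfill\qedsymbol

\end{document}
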